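\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esup}{ess\,sup}
\DeclareMathOperator*{\einf}{ess\,inf}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title[Self-similar potential flow for arbitrary Riemann data]{Existence of self-similar polytropic potential flow for arbitrary two-dimensional Riemann data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider unsteady potential flow of a polytropic gas with $1<\gamma<2$ in the plane or in a sector bounded by solid walls. We prove that all bounded irrotational initial data that are constant along rays have a global self-similar weak solution whose jumps are compressive. No smallness, symmetry or wave pattern is assumed. In particular, shock reflection by a wedge has a solution for every wedge angle and shock strength, including the range beyond detachment. The same holds for shock diffraction at a corner and for uniform flow onto a wedge. The solutions are strong limits of viscous approximations.
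\end{abstract}

\maketitle

\section{Introduction}

Potential flow of a polytropic gas is governed by conservation of mass and Bernoulli's law. With a suitable unit of density they read
\begin{equation}\label{eq:pf}
\varrho_t+\dv(\varrho\nabla\phi)=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+\tfrac12\varrho^{\gamma-1}=0 .
\end{equation}
Here $\varrho$ is the density, $\nabla\phi$ the velocity, and the sound speed $c$ is given by $c^2=\frac{\gamma-1}2\varrho^{\gamma-1}$. We work in two space dimensions and assume $1<\gamma<2$ throughout. This includes the range $1<\gamma\le5/3$ of ideal gases.

The \emph{Riemann problem} prescribes an initial density and velocity that are constant along rays. In polar coordinates $(r,\alpha)$,
\begin{equation}\label{eq:data}
\phi|_{t=0}=\phi_0=rf(\alpha),\qquad \varrho|_{t=0}=\varrho_0(\alpha).
\end{equation}
The problem is invariant under dilations of space-time, so one looks for solutions $\phi=t\psi(\xi)$, $\varrho=\varrho(\xi)$ with $\xi=x/t$. The pseudo-potential $\chi=\psi-|\xi|^2/2$ then satisfies
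\begin{equation}\label{eq:chi}
\dv(\varrho\nabla\chi)+2\varrho=0,\qquad \varrho^{\gamma-1}=-2\chi-|\nabla\chi|^2 .
\end{equation}
This equation is elliptic where the pseudo-Mach number $L=|\nabla\chi|/c$ is less than $1$, and hyperbolic where $L>1$.

The known constructions of transonic solutions start from a conjectured wave pattern. The hyperbolic part is written down explicitly and the elliptic part is found from a free boundary problem. The ellipticity principle of Elling and Liu \cite{EL05} keeps the type from changing along the way. This method needs a simple pattern, and in general there is none. For weak shocks meeting thin wedges, for example, computations show a whole sequence of supersonic patches and triple points \cite{TH}.

Theorem \ref{th:main} below solves the Riemann problem for every Lipschitz $f$ and every bounded $\varrho_0\ge0$, without reference to any pattern. Theorem \ref{th:wall} does the same in a sector with solid walls. The proof has three parts.
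\begin{enumerate}
\item We use a viscous approximation for which $\chi$ has no local minima. The Gauss--Bonnet formula for its level curves then bounds the dissipation, and provides a flow angle that is single-valued off controlled cuts.
\item We prove a compactness theorem that allows change of type, stagnation, vacuum and unbounded flow angles.
\item We recover the initial data from two monotonicity estimates along the level curves. These replace the energy estimate, which is unavailable because the energy of \eqref{eq:pf} is convex only at subsonic states \cite{E15}.
\end{enumerate}

Global solutions were previously known for particular patterns. Chen and Feldman \cite{CF10,CF18} constructed regular shock reflections, under a condition on the incident shock for all wedge angles up to detachment; see also \cite{E10}. Supersonic flow onto a wedge with an attached shock is treated in \cite{EL08,BCF}, and symmetric interactions of four shocks or four rarefactions in \cite{CCHLW,LZ}. For Mach reflection there is a local stability theorem \cite{SChen}. For diffraction at a convex corner, \cite{CFHX} shows that no regular solution is subsonic up to the corner. A recent account of the field is in \cite{CFGX}.

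Compensated compactness \cite{Tartar,Murat,DiPerna} was brought to \emph{steady} transonic flow by Morawetz \cite{M85,M95}, who assumed bounds excluding stagnation and vacuum. Chen, Slemrod and Wang \cite{CSW} excluded vacuum, but still assumed no stagnation and a bounded flow angle. Chen, Giron and Schulz \cite{CGS} treated supersonic flow with vacuum for $\gamma=3$. For self-similar flow, \cite{HWW} gives compactness in the sonic-subsonic case. We use Chaplygin's separated solutions as entropies, following Morawetz, and the comparison of exponential entropies goes back to DiPerna. Identity \eqref{eq:ent} is a geometric form of the entropy inequality of Osher, Hafez and Whitlow \cite{OHW}. A viscous Bernoulli law appears in \cite{GM}.

\section{The existence theorem for self-similar polytropic potential flows}

We work on the flat cone $\mathcal C$ with metric $dr^2+r^2d\alpha^2$, $\alpha\in\R/\Theta\Z$. The plane is the case $\Theta=2\pi$. Other angles are needed for walls.

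A \emph{weak solution} of \eqref{eq:chi} is a locally Lipschitz $\chi$ with $2\chi+|\nabla\chi|^2\le0$ a.e.\ and
\begin{equation}\label{eq:weak}
\int\varrho\,(\nabla\chi\cdot\nabla\zeta-2\zeta)\,d\xi=0
\end{equation}
for all Lipschitz $\zeta$ with compact support. A point $\xi_0\ne0$ is a \emph{jump point} if $\nabla\chi(\xi_0+\delta x)$ converges in $L^1_{\rm loc}$, as $\delta\downarrow0$, to a function with two different constant values $a_\pm$ on half-planes $\pm x\cdot n>0$. The solution is \emph{admissible} if $(a_+-a_-)\cdot n<0$ at every jump point. When mass crosses the jump, this is the usual entropy condition that density increases in the direction of the flow.

\begin{theorem}[Riemann problem]\label{th:main}
Let $1<\gamma<2$ and $\Theta>0$. Let $f$ be Lipschitz and $\varrho_0\ge0$ bounded and measurable on $\R/\Theta\Z$. Then \eqref{eq:chi} has an admissible weak solution on $\mathcal C$ such that, as $t\downarrow0$,
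\[
t\psi(\cdot/t)\to\phi_0\ \text{ in }W^{1,1}_{\rm loc}(\mathcal C),\qquad \varrho(\cdot/t)\to\varrho_0\ \text{ in }L^1_{\rm loc}(\mathcal C).
\]
\end{theorem}

\begin{remark}
We do not prove uniqueness or piecewise smoothness. In particular we do not show that the solution agrees with those of \cite{CF18,BCF} when the latter exist, or that it equals the planar wave solution outside a compact set.
\end{remark}

The proof occupies Sections \ref{s:ent}--\ref{s:end}.

\section{Normalized variables and entropies}\label{s:ent}

Let $\beta=1/(\gamma-1)>1$. Where $\chi<0$ put
\[
w=\sqrt{-2\chi},\qquad v=-\nabla w,\qquad q=|v|,\qquad y=1-q^2,\qquad\rho=y^\beta .
\]
Then $\nabla\chi=wv$ and $\varrho=w^{2\beta}\rho$, and \eqref{eq:chi} becomes
\begin{equation}\label{eq:norm}
\dv(\rho v)=\rho\sigma/w,\qquad\dv v^\perp=0,\qquad\sigma=(2\beta+1)q^2-2 .
\end{equation}
This is the steady system with a source. Its states fill the closed unit disc, from stagnation $q=0$ to vacuum $q=1$. We have $L^2=-q\rho'/\rho=2\beta q^2/y$, and $L=1$ at $q_c=(2\beta+1)^{-1/2}$.

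Write $v=qe$ with $e=(\cos\theta,\sin\theta)$. Let $a^\perp=(-a_2,a_1)$ and $a\wedge b=a^\perp\cdot b$, extended bilinearly to $\mathbb C^2$. Define
\[
B=\int_{q_c}^q\frac{\rho\,dq}q\in(-\infty,B_1],\qquad K=\frac{L^2-1}{\rho^2},\qquad\omega=\int_0^B\sqrt{K_+}\,dB .
\]
Then $\omega$ is bounded, $K>-1$, and $dK/dq=(\gamma+1)L^4/(q\rho^2)>0$. If $a_\theta=-b_B$ and $a_B=-Kb_\theta$, direct differentiation shows that the \emph{entropy} $Q=a\rho v+bv^\perp$ satisfies
\begin{equation}\label{eq:mult}
dQ=(a+b_\theta/\rho)\,d(\rho v)+(qb)_q\,d(v^\perp).
\end{equation}

The equation $F_{BB}=-k^2KF$ has Chaplygin's solution $F_k=q^kh_k(q^2)$, where $h_k(0)=1$ and
\begin{equation}\label{eq:hyp}
\tau(1-\tau)h_k''+\big(k+1-(k+1-\beta)\tau\big)h_k'+\tfrac12\beta k(k+1)h_k=0 .
\end{equation}
The Taylor coefficients of $h_k$ satisfy
\[
(n+1)(n+k+1)c_{n+1}=\big(n(n+k-\beta)-\tfrac12\beta k(k+1)\big)c_n .
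\]
Hence for $n\ge1$ the quotient $c_n/k$ is holomorphic in $\operatorname{Re}k>-1$ and is $O(n^{-\beta-2})$ locally uniformly in $k$. Thus $(h_k-1)/k$ is holomorphic with values in $C^2[0,1]$. The choice $a=k^{-1}\partial_BF_k\,e^{ik\theta}$, $b=-iF_ke^{ik\theta}$ gives
\[
Q_k=e^{kz}U_k,\qquad z=\log q+i\theta,\qquad U_k=\big(h_k+\tfrac2kq^2h_k'\big)v-ih_kv^\perp .
\]
In particular $Q_0=\rho v-iv^\perp$ and $Q_1=2(\Pi-P(0)I)(1,i)^T$, where
\[
\Pi=\rho\,v\otimes v+PI,\qquad P(q)=\frac{\rho^\gamma}{2(\beta+1)},\qquad P'=-\rho q .
\]

Let $\Phi_k,\Psi_k$ be the two coefficients in \eqref{eq:mult} for $Q=Q_k$. Then $\rho\Phi_k=e^{kz}\big((k+1)h_k+\frac2kq^2h_k'\big)$, which vanishes at $q=1$ by \eqref{eq:hyp}. It follows that
\begin{equation}\label{eq:vac}
U_k=-h_k(1)(ke+ie^\perp)\qquad\text{at }q=1,
\end{equation}
and that, locally uniformly for real $k\ge1$,
\begin{equation}\label{eq:mb}
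|Q_k|\le Cq^2,\quad\rho|\Phi_k|\le Cqy,\quad|\Psi_k|\le Cq,\quad\rho|\partial_q\Phi_k|+|\partial_q\Psi_k|\le C .
\end{equation}

Finally fix $\Phi(q)$ with $\Phi'=1/(\rho q)$, and let $\Lambda=\rho\Phi$. The function $\Lambda-\log q$ is continuous on $[0,1]$. As $y\to0$ we have $\Lambda=\frac y{2(\beta-1)}+O(y^p)$, where $p=\min(\beta,3/2)>1$. With $\beta'=\beta/(\beta-1)$ this gives
\begin{equation}\label{eq:Lam}
\begin{gathered}
q|\Lambda|\le Cy,\qquad Z:=(1-\Lambda)q^2+\Lambda\sigma-1\ge-Cy^p,\\
q(1-q+\Lambda q)\le\tfrac12\beta'y+Cy^p .
\end{gathered}
\end{equation}

\section{Compactness without bounds on speed or flow angle}

Let $\mathcal S=((0,1]\times\R)\cup\{o\}$ be the set of pairs $(q,\theta)$ together with a stagnation state $o$, at which $v$ and all $Q_k$ vanish. For $Q\in\mathbb C^2$ let $[Q]=\frac1{2i}Q\wedge\bar Q\in\R$.

For real $\kappa\neq0$, the function $F_{-i\kappa}$ solves the real equation
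\begin{equation}\label{eq:Y}
Y_{BB}=\kappa^2KY .
\end{equation}
The Wronskian of its real and imaginary parts is constant. Evaluating it as $q\to0$ gives
\begin{equation}\label{eq:wr}
[Q_{-i\kappa}]=\rho q^2e^{2\kappa\theta},
\end{equation}
which is also true for $\kappa=0$. So for every real solution $Y$ of \eqref{eq:Y}, the entropy
\[
Y^\pm=e^{\pm\kappa\theta}\big(\pm\kappa^{-1}Y_B\,\rho v-Yv^\perp\big)
\]
is a linear combination of $Q_{\mp i\kappa}$ and its conjugate. For $\kappa\ge1$ let $G=G_\kappa$ be the solution with $G=1$, $G_B=0$ at $B=0$. Let $A=A_\kappa$ be the solution that equals $G\int_B^{B_1}G^{-2}$ for $B\ge0$. Then
\begin{equation}\label{eq:AG}
A^\pm\wedge G^\pm=\pm\kappa^{-1}\rho q^2e^{\pm2\kappa\theta}.
\end{equation}

\begin{lemma}\label{l:ode}
As $\kappa\to\infty$, uniformly on $\mathcal S$,
\[
|G^\pm|\le q\,e^{\pm\kappa\theta+\kappa\omega+o(\kappa)},\qquad|A^\pm|\le\rho q\,e^{\pm\kappa\theta-\kappa\omega+o(\kappa)} .
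\]
Moreover $G_\kappa^+\wedge G_{2\kappa}^+\ge0$ for $B\ge0$, and $G_\kappa^+\wedge G_{2\kappa}^+\ge e^{3\kappa(\theta+\omega)-o(\kappa)}$ uniformly for $B$ in compact subsets of $(0,B_1)$.
\end{lemma}

\begin{proof}
Primes denote $\partial_B$. On $B>0$ the function $\ell_\kappa=G'/(\kappa G)$ solves $\ell_\kappa'=\kappa(K-\ell_\kappa^2)$ with $\ell_\kappa(0)=0$. Since $K$ increases, $0<\ell_\kappa<\sqrt K$. Also $\int_0^B(K-\ell_\kappa^2)=\ell_\kappa/\kappa\to0$. Hence $\ell_\kappa\to\sqrt K$ in $L^1(0,B_1)$, and $G=e^{\kappa\omega+o(\kappa)}$.

Since $K\,dB\le d(1/\rho)$ and $G$ increases, $0\le\rho G'\le\kappa^2G$. The function $A$ is convex and nonnegative on $[0,B_1]$ and vanishes at $B_1$, so $A'\le0$. From $AG'-A'G=1$ we get $|A'|\le1/G$. Also $A\le(B_1-B)/G\le C\rho/G$. This proves the upper bounds for $B\ge0$.

On $[-\eta,0]$ the quantity $Y^2+Y'^2/\kappa^2$ changes by a factor of at most $e^{2\kappa\eta}$. On $B<0$ the quantity $Y^2+Y'^2/(\kappa^2|K|)$ is nondecreasing. As $\eta$ is arbitrary, the upper bounds hold for $B<0$.

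Finally,
\[
G_\kappa^+\wedge G_{2\kappa}^+=\rho q^2e^{3\kappa\theta}G_\kappa G_{2\kappa}\,d_1,\qquad d_1=\ell_{2\kappa}-\ell_\kappa .
\]
With $d_0=\sqrt K-\ell_\kappa$ we have
\[
d_0'=(\sqrt K)'-\kappa(\sqrt K+\ell_\kappa)d_0,\qquad d_1'=\ell_\kappa'-2\kappa(\ell_\kappa+\ell_{2\kappa})d_1 .
\]
Thus $d_1\ge0$. On compact subsets of $(0,B_1)$ we obtain in turn $d_0\ge c/\kappa$, $\ell_\kappa'\ge c$ and $d_1\ge c/\kappa$.
\end{proof}

\begin{proposition}\label{p:red}
Let $\av\cdot$ be integration against a probability measure $\nu$ on $\mathcal S$. Suppose that
\begin{equation}\label{eq:com}
\av{Q\wedge Q'}=\av Q\wedge\av{Q'}
\end{equation}
for all $Q,Q'\in\{Q_k,\bar Q_k:k\ge1\}$. Then $v$ is constant $\nu$-a.e. If $\av{\rho q^2}=0$, the values $k=1,2$ suffice.
\end{proposition}

\begin{proof}
Relation \eqref{eq:com} is bilinear and survives the addition of constants. So it holds for the rows of $\Pi$.

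\emph{Step 1: the case $\av{\rho q^2}=0$.} Here $\Pi=P(0)I$ at $o$ and $\Pi=0$ a.e.\ elsewhere. Thus $\av{\det\Pi}=\det\av\Pi$ gives $\nu(\{o\})\in\{0,1\}$. If $\nu(\{o\})=0$, then $q=1$ a.e., and we argue as for the eikonal equation \cite{ADM}. By \eqref{eq:vac},
\[
[Q_2(1,\theta)-Q_2(1,\theta')]=-2h_2(1)^2\big(1-\cos(\theta-\theta')\big)^2\big(2+\cos(\theta-\theta')\big).
\]
By \eqref{eq:com} this has zero mean under $\nu\otimes\nu$. Gauss's formula gives $h_2(1)=2\Gamma(\beta+1)/(\Gamma(3-x_1)\Gamma(3-x_2))$, where $x_1,x_2$ are the roots of $x^2+(\beta-2)x-3\beta$. Both are less than $3$, so $h_2(1)>0$ and $v$ is constant.

From now on the measure $m=\rho q^2\nu$ is nonzero.

\emph{Step 2: a gain of moments.} Let $\kappa\in\R$ and $\av{q^2e^{2\kappa\theta}}<\infty$. Suppose that
\begin{equation}\label{eq:rh}
|\av{[E]}|\le C_0\av{|E|}^2\qquad\text{for all }E\in\operatorname{span}\{Q_{t-i\kappa}:t\ge0\}.
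\end{equation}
We claim that $\av{q^2e^{2\kappa\theta+\delta|\theta|}}<\infty$, with $\delta>0$ locally uniform in $\kappa$ for given $\nu$ and $C_0$.

Put $k_0=-i\kappa$ and $k_1=t_1-i\kappa$, with $t_1>0$ chosen so that $h_{k_1}(1)\ne0$. This is possible because $h_k(1)$ is holomorphic and $h_0=1$. At $q=1$, \eqref{eq:vac} gives $[Q_{k_1}]=-t_1|h_{k_1}(1)|^2e^{2\kappa\theta}$. Together with \eqref{eq:wr} this shows that, for small $c,c'>0$,
\[
[Q_{k_0}]-c[Q_{k_1}]\ge c'q^2e^{2\kappa\theta}\qquad\text{on }\mathcal S.
\]

For $0<h\le1/n$ let $E_j$ be the $n$th forward difference quotient of $k\mapsto Q_k$ at $k_j$, with step $h$. Put $z_h=(e^{hz}-1)/h$. Since $\operatorname{Re}z\le0$, we have $|z_h|\le\min(|z|,2/h)$. The discrete Leibniz rule and Cauchy's estimates for $U_k$ give, for $0<\eta\le1/2$,
\[
|E_j-z_h^nQ_{k_j}|\le Cqe^{\kappa\theta}\sum_{l=1}^n(2n)^l|z_h|^{n-l}\le Cqe^{\kappa\theta}\big(\eta|z_h|^n+(2n/\eta)^n\big).
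\]
Let $X=qe^{\kappa\theta}|z_h|^n\in L^2(\nu)$. For a fixed small $\eta$ we get
\[
[E_0]-c[E_1]\ge\tfrac12c'X^2-(Cn)^{2n}q^2e^{2\kappa\theta}.
\]
So \eqref{eq:rh} implies $\av{X^2}\le C\av X^2+(Cn)^{2n}\av{q^2e^{2\kappa\theta}}$. For every $D>0$,
\[
\av X\le e^{|\kappa|D}D^n+\nu(q>0,\,|z|>D)^{1/2}\av{X^2}^{1/2}.
\]
Choose $D$ so large that the last term can be absorbed, and let $h\downarrow0$. This gives
\[
\av{q^2e^{2\kappa\theta}\theta^{2n}}\le(Cn)^{2n}\big(1+\av{q^2e^{2\kappa\theta}}\big),
\]
with $C$ independent of $n$ and locally uniform in $\kappa$. The claim follows.

\emph{Step 3: all exponential moments are finite.} The kernel $\av{Q_k\wedge\bar Q_l}$ has rank at most two on $k,l\ge1$. For $k,l\ge0$ the function $\av{Q_{k+t}\wedge\bar Q_{l+t}}$ is continuous for $t\ge0$ and analytic for $t>0$, because the factor $e^{i(k-l)\theta}$ does not depend on $t$. Hence all $3\times3$ minors vanish on $k,l\ge0$. The kernel therefore equals a finite sum
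\[
\sum_{i,j}c_{ij}\av{Q_k\wedge\bar Q_{l_i}}\av{Q_{k_j}\wedge\bar Q_l}
\]
with fixed $l_i,k_j\ge0$. This gives \eqref{eq:rh} for $\kappa=0$.

By Step 2, $0$ lies in the interior $\mathcal I$ of the interval $\{\kappa:\av{q^2e^{2\kappa\theta}}<\infty\}$. Analytic continuation extends \eqref{eq:com} to all $Q_k,\bar Q_k$ with $\operatorname{Re}k\ge0$ and $-\operatorname{Im}k\in\mathcal I$. So \eqref{eq:rh} holds with $C_0=1$ for all $\kappa\in\mathcal I$, and Step 2 shows $\mathcal I=\R$. In particular \eqref{eq:com} applies to $\rho v$, $A^\pm$ and $G^\pm$.

\emph{Step 4: $\theta$ is bounded $m$-a.e.} Cramer's rule and \eqref{eq:com} give
\begin{equation}\label{eq:cr}
\av{E_1\wedge E_2}\av Q=\av{Q\wedge E_2}\av{E_1}-\av{Q\wedge E_1}\av{E_2}.
\end{equation}
Take for $E_1,E_2$ the rows of $\Pi$. Since $\av{\det\Pi}>0$ and $|\Pi|\le C\rho$,
\begin{equation}\label{eq:rho}
|\av Q|\le C\av{\rho|Q|}.
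\end{equation}
Let $M(\kappa)=\int e^{2\kappa\theta}dm$ and $\kappa\ge1$. By \eqref{eq:AG},
\begin{equation}\label{eq:M}
M(\pm\kappa)\le\kappa\,|\av{A^\pm}|\,|\av{G^\pm}| .
\end{equation}
By \eqref{eq:rho} and Lemma \ref{l:ode}, both $|\av{A^\pm}|$ and $|\av{G^\pm}|$ are at most $e^{C\kappa}M(\pm\kappa)^{1/2}$. Then \eqref{eq:cr} with $(Q,E_1,E_2)=(A^+,A^-,G^-)$ gives $|\av{A^+}|\le e^{C\kappa}M(-\kappa)^{-1/2}$. Inserting this in \eqref{eq:M} yields $M(\kappa)M(-\kappa)\le e^{C\kappa}$. Since each factor is at least $e^{-C\kappa}$, the angle $\theta$ is bounded $m$-a.e.

\emph{Step 5: $\theta$ is constant $m$-a.e.} With respect to $m$, let
\[
R_+=\esup(\theta+\omega),\qquad R_-=\einf(\theta-\omega).
\]
By \eqref{eq:rho}, $|\av{A^\pm}|$ and $|\av{G^\pm}|$ are at most $e^{\pm\kappa R_\pm+o(\kappa)}$. We claim that
\begin{equation}\label{eq:loc}
|\av{A_\kappa^-}|\le e^{-\kappa R_++o(\kappa)} .
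\end{equation}
We use \eqref{eq:cr} with $Q=A_\kappa^-$, which vanishes at vacuum.

If $\esup\theta=R_+$, take $(E_1,E_2)=(A^+,G^+)$. Then $\av{E_1\wedge E_2}=e^{2\kappa R_++o(\kappa)}$ and $|\av{Q\wedge E_j}|\le e^{o(\kappa)}$. This gives \eqref{eq:loc}.

If $\esup\theta<R_+$, take $E_j=G^+_{j\kappa}$ for $j=1,2$. The set $B\le0$ contributes at most $e^{3\kappa\esup\theta+o(\kappa)}$ in absolute value to $\av{E_1\wedge E_2}$. Elsewhere the integrand is nonnegative. For small $\eta>0$, the set $\theta+\omega>R_+-\eta$ has positive $m$-measure within some compact range of $B\in(0,B_1)$. Lemma \ref{l:ode} therefore gives $\av{E_1\wedge E_2}\ge e^{3\kappa R_+-o(\kappa)}$. Also
\[
|\av{E_j}|\le e^{j\kappa R_++o(\kappa)},\qquad|\av{Q\wedge E_j}|\le e^{(j-1)\kappa R_++o(\kappa)},
\]
and \eqref{eq:loc} follows again.

Now \eqref{eq:M} gives $M(-\kappa)\le e^{-\kappa(R_++R_-)+o(\kappa)}$, that is, $2\einf\theta\ge R_++R_-$. The reflection $\theta\to-\theta$ gives $2\esup\theta\le R_++R_-$. So $\theta$ is constant $m$-a.e.

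\emph{Step 6: $q$ is constant.} Let $e_0$ be the direction found in Step 5. Then $\nu$-a.e., including at vacuum and at $o$,
\[
\Pi e_0-q_c\rho v=g(q)e_0,\qquad\Pi e_0^\perp=P(q)e_0^\perp,\qquad g=P+\rho q^2-q_c\rho q .
\]
So $\av{gP}=\av g\av P$. Since $g'=(q-q_c)(\rho q)'$, both $g$ and $P$ are strictly decreasing. Hence $q$ is constant. Its value lies in $(0,1)$ because $m\ne0$, so $v$ is constant.
\end{proof}

We use the div-curl lemma in the following form \cite{Tartar,Murat}. If two uniformly bounded sequences of planar vector fields converge weakly and their divergences are bounded as measures, then their wedge products converge weakly to the wedge product of the limits.

\begin{proposition}\label{p:comp}
Let $U\subset\R^2$ be a disc and $(q_n,\theta_n):U\to\mathcal S$ measurable. Suppose there are fields $Q_{k,n}$, continuous in $k\ge1$, with the following properties locally uniformly in $k$: they are uniformly bounded, their divergences are bounded as measures, and $Q_{k,n}-Q_k(q_n,\theta_n)\to0$ in $L^1(U)$. Then the velocities $v_n$ are precompact in $L^1(U)$.
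\end{proposition}

\begin{proof}
Let $\nu_x$ be the Young measure of a subsequence of $v_n$. Let $X$ be the set of $x$ for which $\nu_x$ is not a Dirac mass. We first show that for all $\eta,D>0$,
\begin{equation}\label{eq:van}
\sup_{c\in2\pi\Z}\big|\{x\in X:q_n>\eta,\ |\theta_n-c|\le D\}\big|\to0 .
\end{equation}
Give $\mathcal S$ the topology of the one-point compactification of $(0,1]\times\R$. For any $c_n\in2\pi\Z$, let $\nu_x'$ be a Young measure of a subsequence of $(q_n,\theta_n-c_n)$. For $g\in C_c^\infty(1,\infty)$ the entropy $\int g(k)Q_k\,dk$ is continuous on $\mathcal S$, by the Riemann--Lebesgue lemma. The div-curl lemma gives \eqref{eq:com} for these entropies and their conjugates. Letting $g$ concentrate, we see that $\nu'_x$ satisfies the hypothesis of Proposition \ref{p:red} for a.e.\ $x$. So either $\nu_x'=\delta_o$, or $\nu_x'$ has no mass at $o$ and its image $\nu_x$ is a Dirac mass. On $X$ only the first case is possible, which proves \eqref{eq:van}.

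Let $\zeta\in L^\infty(X)$ and $g\ge0$. Expanding the square and using \eqref{eq:van} and the Riemann--Lebesgue lemma gives
\[
\int g(k)\Big|\int_X\zeta\,Q_k(q_n,\theta_n)\,dx\Big|^2dk\to0 .
\]
So along a subsequence, $Q_k(q_n,\theta_n)\rightharpoonup0$ on $X$ for a.e.\ $k>1$. The function $[Q_k]$ depends only on $q$. For these $k$ the div-curl lemma gives $\int[Q_k]\,d\nu_x=0$ for a.e.\ $x\in X$. By analyticity in $k>0$ and continuity, the same holds for $k=0$. Thus $\int\rho q^2d\nu_x=0$ on $X$.

The entropies $Q_1,Q_2$ are functions of $v$, and they satisfy \eqref{eq:com} for $\nu_x$. The last statement of Proposition \ref{p:red} now gives $|X|=0$.
\end{proof}

\section{The viscous problem}

For large $R$ choose smooth $f_R$, uniformly Lipschitz, with $f_R\to f$ in $H^1$. Choose smooth $\varrho_R>0$, uniformly bounded, with $\varrho_R\to\varrho_0$ a.e. Let
\[
\Omega=\{r<R+f_R(\alpha)\},\qquad\rho_b=R^{-2\beta}\varrho_R .
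\]
Let $0<\eps<1/R$. Replace the tip $r<\sqrt\eps$ of the cone by a fixed smooth rotationally symmetric cap, scaled by $\sqrt\eps$, whose curvature has one sign. Its total curvature is $2\pi-\Theta$. Let $a(t)\le2/\sqrt\eps$ be smooth, nonincreasing, and equal to $1/t$ for $t\ge\sqrt\eps$.

The unknowns are $w$ and a second speed $s\in(0,1)$. As before $v=-\nabla w=qe$. \emph{For viscous solutions, $\rho,y,\sigma,\Phi,\Lambda$ are evaluated at $s$.} With $n$ the outer normal, the problem is
\begin{gather}
\eps\dv v=q^2-s^2,\qquad\dv(\rho v-\eps\nabla\rho)=\rho S\qquad\text{in }\Omega,\label{eq:visc}\\
w=R,\qquad(\eps\nabla\rho-\rho v)\cdot n=\rho_b(1-\rho)\qquad\text{on }\partial\Omega.\label{eq:bc}
\end{gather}

\begin{proposition}\label{p:visc}
There is a solution, smooth on $\bar\Omega$, with $|S-\sigma a(w)|\le\eps$ and $0<s<1$. The function $w$ is Morse, has no local maximum in $\Omega$, and satisfies $\partial_nw>0$ on $\partial\Omega$. At distance at least $2\eps$ from $\partial\Omega$,
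\begin{equation}\label{eq:har}
q\le C,\qquad\eps|\nabla\rho|\le C\rho,
\end{equation}
with $C$ independent of $\eps$ and $R$.
\end{proposition}

\begin{proof}
The first equation is equivalent to $\eps^2\Delta e^{w/\eps}=s^2e^{w/\eps}$. Given a continuous $\hat\rho:\bar\Omega\to[0,1]$, solve this linear Dirichlet problem with $s^2=1-\hat\rho^{\gamma-1}$. Then $w$ is bounded in $W^{2,4}$ independently of $\hat\rho$, and $\partial_nw\ge0$.

The function $b(\rho)=\rho(1-\rho^{\gamma-1})/(1-\rho)$ is continuous and nonnegative on $[0,1]$. Solve the linear problem
\begin{gather*}
-\eps\Delta\rho+v\cdot\nabla\rho+\big(q^2/\eps+2a(w)\big)\rho=\big(1/\eps+(2\beta+1)a(w)\big)b(\hat\rho)(1-\rho),\\
\eps\partial_n\rho+(\partial_nw+\rho_b)\rho=\rho_b\quad\text{on }\partial\Omega.
\end{gather*}
The constants $0$ and $1$ are a subsolution and a supersolution. The strong maximum principle and Hopf's lemma give $0<\rho<1$ on $\bar\Omega$. The map $\hat\rho\mapsto\rho$ is continuous and compact, so Schauder's theorem gives a fixed point. It is smooth and solves \eqref{eq:visc}, \eqref{eq:bc} with $S=\sigma a(w)$. By Hopf's lemma $\partial_nw>0$.

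Now make $w$ Morse by a $C^4$-small change in the interior, and redefine $s$ and $S$ by \eqref{eq:visc}. At a critical point $\eps\Delta w=s^2>0$, so there is no local maximum. Finally, \eqref{eq:har} follows from Harnack's inequality and interior gradient estimates on discs of radius $\eps$, applied first to $e^{w/\eps}$ and then to $\rho$.
\end{proof}

Define
\begin{align*}
\mathbf F&=\big(\Lambda-1+\log(q/s)\big)v-\eps\Phi\nabla\rho,\\
\mu&=\frac{q^2-s^2}\eps\log\frac qs+2\beta\eps\frac{|\nabla s|^2}y\ \ge\ \frac{2(q-s)^2}\eps+2\beta\eps\frac{|\nabla s|^2}y .
\end{align*}
Let $H=-\dv e$ be the curvature of the level curves of $w$. From \eqref{eq:visc},
\begin{align*}
\dv\big(\Phi(\rho v-\eps\nabla\rho)\big)&=\Lambda S+v\cdot\nabla\log s+2\beta\eps|\nabla s|^2/y,\\
\dv\big((\log(q/s)-1)v\big)&=\log(q/s)\dv v+qH-v\cdot\nabla\log s .
\end{align*}
The field $\mathbf F$ is in $W^{1,1}$, and adding gives
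\begin{equation}\label{eq:ent}
\dv\mathbf F=\mu+\Lambda S+qH .
\end{equation}
The first part of $\mathbf F$ is a continuous function of $(s,v)\in[0,1]\times\R^2$. The second part is at most $C\eps|\nabla s|\le C\sqrt{\eps\mu}$, by \eqref{eq:Lam}. Since $q-q\log(q/s)\le s$, \eqref{eq:bc} gives
\begin{equation}\label{eq:IR}
\int_{\partial\Omega}\mathbf F\cdot n\le I_R:=\int_{\partial\Omega}\sup_{0<s<1}\big(s-\rho_b(1-\rho)\Phi\big).
\end{equation}

From here on $t$ denotes a level of $w$. Let $N(t)$ be the number of components of $\{w<t\}$. For regular $t<R$ they are discs, because $w$ has no local maximum. The Gauss--Bonnet formula gives
\begin{equation}\label{eq:GB}
\int_{w=t}H\ge2\pi(N-1)_++\begin{cases}\Theta&\text{if $\{w<t\}$ contains the cap,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Let $\lambda^\eps$ be the image of $\mu\,d\xi$ under $w$, plus the measure $2\pi(N-1)_+dt$.

\begin{lemma}\label{l:comp}
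Consider viscous solutions with $\eps\to0$, where $R$ may vary. Let $U$ be a flat disc at positive distance from the tip and from the boundaries. Suppose that $0<\delta\le w\le T$ on $U$ and that $\lambda^\eps([\delta,T])$ is bounded. Then along a subsequence $v$ and $se$ converge in $L^1(U)$ to the same limit. If $\mu_\infty$ is the weak limit of $\mu$, the limit satisfies
\begin{equation}\label{eq:mom}
|\dv\Pi(v)|\le C(\mu_\infty+y/w)\qquad\text{in }U,
\end{equation}
with $C$ independent of the sequence.
\end{lemma}

\begin{proof}
\emph{Cuts.} Choose a metric within a factor $2$ of the given one for which the gradient flow of $w$ has no saddle connections \cite{Smale}. Consider the graph whose vertices are the minima and whose edges are the descending manifolds of the saddles. There are no maxima, so this graph is homotopy equivalent to the disc $\Omega$. Hence it is a tree.

Choose a root. Cut $\Omega$ along the half-edge from each saddle to the endpoint farther from the root. Cut it also along one trajectory from $\partial\Omega$ to the root. The cuts are disjoint and contain all zeros of $v$. Each interior cut contains one zero of index $1$ and one of index $-1$. So $v$ has a continuous angle $\theta$ on $U$ minus the cuts.

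The function $w$ is monotone on each cut. The number of cuts crossing a regular level $t$ is thus the number of minima below $t$ minus the number of saddles below $t$, which is $N(t)$. Therefore
\begin{equation}\label{eq:cuts}
\int_{\text{cuts}\,\cap\,U}q\le C\int_\delta^TN\,dt\le C' .
\end{equation}

\emph{Entropy production.} By \eqref{eq:har}, $\eps(\dv v)^2\le C\mu$. Since $v$ is a bounded gradient, integration by parts gives
\begin{equation}\label{eq:cz}
\int\zeta^2\eps|\nabla v|^2\le C\int\zeta^2\mu+o(1)\qquad\text{for }\zeta\in C_c^\infty(U).
\end{equation}
Put $j_1=\eps\nabla\rho+\rho(s-q)e$ and $j_2=(s-q)e^\perp$. Then
\[
\dv(\rho se)=\rho S+\dv j_1,\qquad\dv(se^\perp)=\dv j_2 .
\]
Let $\varpi$ be a smooth function of $q/s$ that vanishes for $q/s\le1/4$ and equals $1$ for $q/s\ge1/2$. For $k\ge1$ evaluate $Q_k,\Phi_k,\Psi_k$ at $(s,\theta)$ and set
\[
\tilde Q_k=\varpi\,(Q_k-\Phi_kj_1-\Psi_kj_2).
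\]
By \eqref{eq:mb} and \eqref{eq:har}, $|\tilde Q_k|\le Cq$ and $|\tilde Q_k-Q_k|\le C\sqrt{\eps\mu}$. Off the cuts, \eqref{eq:mult} gives
\[
\dv\tilde Q_k=\varpi\Phi_k\rho S-j_1\cdot\nabla(\varpi\Phi_k)-j_2\cdot\nabla(\varpi\Psi_k)+Q_k\cdot\nabla\varpi .
\]
On the support of $\varpi$ we have $s|\nabla\theta|\le4|\nabla v|$. On the support of $\nabla\varpi$ we have $s\le2|q-s|$. So \eqref{eq:mb} gives
\begin{align*}
|j_1|&\le C\rho\big(\eps|\nabla s|/y+|q-s|\big),&\rho|\nabla(\varpi\Phi_k)|&\le C(|\nabla s|+y|\nabla v|),\\
|\nabla(\varpi\Psi_k)|&\le C(|\nabla s|+|\nabla v|),&|Q_k\cdot\nabla\varpi|&\le C|q-s|(|\nabla s|+|\nabla v|).
\end{align*}
Hence $|\dv\tilde Q_k|\le C(y|S|+\mu+\eps|\nabla v|^2)$ off the cuts. The part of $\dv\tilde Q_k$ on the cuts is bounded by \eqref{eq:cuts}.

Proposition \ref{p:comp}, applied on smaller discs, shows that $se$ is precompact. Also $|v-se|=|q-s|\to0$ in $L^2(U)$. The field $\tilde Q_1$ does not jump across the cuts, so the last estimate and \eqref{eq:cz} give \eqref{eq:mom}.
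\end{proof}

\section{The inviscid limit and estimates at large radius}

Fix $R$ and let $\eps\to0$ along a suitable subsequence. Since $a(w)\ge1/R>\eps$, both $\Lambda$ and $S$ are negative for small $s$. Hence $\Lambda S\ge-Ca(w)$. Integrating \eqref{eq:ent} and using \eqref{eq:IR}, \eqref{eq:GB} gives $\int_\Omega\mu\le C_R\eps^{-1/2}$.

Thus $\eps\mu\to0$ in $L^1(\Omega)$ and $q-s\to0$ in $L^2(\Omega)$. Also $q^2\log q\le C\eps\mu$ where $q\ge2$. It follows that
\[
\mathbf F\cdot\nabla w-(1-\Lambda)s^2\to0\qquad\text{in }L^1(\Omega).
\]
The viscous potentials converge weakly in $H^1$ and locally uniformly. Their limit, again called $w$, has $|\nabla w|\le1$ and equals $R$ on $\partial\Omega$. In particular
\begin{equation}\label{eq:low}
w\ge r-f_R .
\end{equation}

Let $g\ge0$ be $C^1$ and vanish on some interval $(-\infty,\delta]$ with $\delta>0$. For the viscous solutions, \eqref{eq:ent} gives
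\begin{equation}\label{eq:test}
\int g(w)(\mu+qH)\le g(R)I_R-\int\big(g'(w)\mathbf F\cdot\nabla w+g(w)\Lambda S\big).
\end{equation}
The right side is bounded above. By \eqref{eq:GB} and the coarea formula, $\lambda^\eps$ is locally bounded on $(0,R]$. Let $\lambda$ be its limit. Lemma \ref{l:comp} now gives $v\to-\nabla w$ and $s\to|\nabla w|$ a.e.\ and in $L^2$ on $\{w>0\}$.

In the rest of this section all quantities refer to the limit. We set $\chi=-w_+^2/2$ and $\varrho=w_+^{2\beta}\rho$. Constants $C$ are independent of $R$.

\emph{Mass.} Test the second equation of \eqref{eq:visc} with $\zeta g(w)$, where $\zeta\ge0$ is Lipschitz and constant near the tip. In the limit,
\[
\int\rho\big(v\cdot\nabla(\zeta g(w))+\sigma\zeta g(w)/w\big)\ge-g(R)\int_{\partial\Omega}\zeta\rho_b,
\]
with equality if $\zeta$ has compact support. Approximating $g=w_+^{2\beta+1}$ gives \eqref{eq:weak} in $\Omega$; the restriction on $\zeta$ is removed by density. Approximating $g=w^{2\beta-1}1_{w>t}$ gives, for a.e.\ $t\in(0,R)$,
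\begin{equation}\label{eq:mass}
\frac1t\int_{w=t}\zeta\varrho q+2\int_{w>t}\frac{\zeta\varrho y}{w^2}\le\frac1R\int_{\partial\Omega}\zeta\varrho_R+\int_{w>t}\frac{\varrho\,v\cdot\nabla\zeta}w .
\end{equation}
For $\zeta=1$ and $0\le t_1<t_2$ this yields
\begin{equation}\label{eq:mass2}
\int_{w>0}\frac{\varrho y}{w^2}\le C,\qquad\int_{t_1<w<t_2}\varrho q^2\le C(t_2^2-t_1^2),\qquad\int_{w<t}\varrho\le Ct^2 .
\end{equation}
The area $V(t)=|\{w<t\}|$ is at most $C(1+t)^2$, by \eqref{eq:low}. H\"older's inequality gives
\begin{equation}\label{eq:y}
\int_{t<w<2t}y\le C,\qquad\int_{w>t}y^p\le Ct^{2-2p}\qquad(t\ge1).
\end{equation}

\emph{Entropy.} Pass to the limit in \eqref{eq:test}, using Fatou's lemma for the last term. We find that $\Lambda\sigma$ is integrable on each set $\{w>\delta\}$. So $q>0$ a.e.\ on $\{w>0\}$. Consequently $V$ is locally absolutely continuous on $(0,R]$, with $V'=\int_{w=t}1/q$ and $V(R)=|\Omega|$. Define
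\[
J(t)=t\int_{w=t}(1-\Lambda)q-V(t)-\tfrac12\Theta t^2,\qquad J_R=RI_R-|\Omega|-\tfrac12\Theta R^2 .
\]
Let $t_0$ be the value of $w_+$ at the tip. Approximating $g=w1_{w>t}$ in the limit of \eqref{eq:test} gives, for a.e.\ $t\in(0,R)$,
\begin{equation}\label{eq:J}
J(t)+\int_{(t,R]}\tau\,d\lambda(\tau)\le J_R-\int_{w>t}Z+\tfrac12\Theta(t_0^2-t^2)_+ .
\end{equation}

We next evaluate $J_R$. As $\rho_b\to0$, the supremum in \eqref{eq:IR} is determined near $s=1$. There $s\le1-y/2$ and $(1-\rho)\Phi\sim y^{1-\beta}/(2(\beta-1))$. The minimum over $y>0$ of $y/2+\rho_by^{1-\beta}/(2(\beta-1))$ is $\beta'\rho_b^{1/\beta}/2$. So the supremum is at most $1-\frac12\beta'\varrho_R^{\gamma-1}R^{-2}+o(R^{-2})$. Expanding the length and area of $\Omega$ gives
\begin{equation}\label{eq:JR}
\limsup_{R\to\infty}J_R\le\tfrac12\int\big(f'^2-f^2-\beta'\varrho_0^{\gamma-1}\big)\,d\alpha .
\end{equation}

\begin{lemma}\label{l:level}
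We have $|w-r|\le C$ and $\int\tau\,d\lambda\le C$. For $C\le t\le R$ the set $E_t=\{r<t+f_R\}\setminus\{w<t\}$ has area at most $C$.
\end{lemma}

\begin{proof}
By the definition of $J$,
\[
\Big(\frac Vt\Big)'=\frac\Theta2+\frac J{t^2}+\frac1t\int_{w=t}\frac{y+\Lambda q^2}q .
\]
Integrate from $t\ge\max(t_0-1,1)$ to $R$, and use \eqref{eq:Lam} and \eqref{eq:y}--\eqref{eq:JR}. This gives $V(t)\ge\frac12\Theta t^2+t\int f_R\,d\alpha-C$. By \eqref{eq:low}, $|E_t|\le C$ for $\max(t_0-1,C)\le t\le R$.

The viscous potentials have no local maximum. So if $t_0>0$, every circle about the tip in $\Omega$ contains a point with $w\ge t_0$. Take the circles $r=2,4,6,\dots$ with $r<t_0-C$. The unit discs about the corresponding points are disjoint and lie in $E_{t_0-1}$. Hence $t_0\le C$.

Suppose that $d=w-r$ is large at some point. Then the disc of radius $d/4$ about it lies in $E_{r+d/2}$, so $d\le C$.

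Finally, the mean of $J$ over $(\delta,2\delta)$ is at least $-C$ for $\delta<1$, because $V(2)\le C$. Average \eqref{eq:J} over this interval and let $\delta\downarrow0$ to bound $\int\tau\,d\lambda$.
\end{proof}

The next lemma shows that little mass moves sideways at large radius. It rests on an anisotropic estimate for $\det\Pi$, in the spirit of \cite{Tartar,Serre}. Let $v^r,v^\alpha$ be the components of $v$ in the orthonormal polar frame, and use the same notation for $\Pi$.

\begin{lemma}\label{l:side}
Let $\vartheta=(\gamma-1)/(2\gamma-1)$. For $C\le t\le R$,
\[
\int_{w>t}\varrho|v^\alpha|r^{-2}\le Ct^{-\vartheta/12}.
\]
\end{lemma}

\begin{proof}
For smooth compactly supported fields $a,b$ in a plane with coordinates $(x,\alpha)$,
\begin{equation}\label{eq:int}
\Big|\iint a\wedge b\Big|\le\|\dv b\|_1\sup_x\int|a_1|\,d\alpha+\|\dv a\|_1\sup_x\int|b_1|\,d\alpha .
\end{equation}
To see this, multiply $\dv b$ by $\int_{-\infty}^\alpha a_1$ and integrate by parts.

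Consider an annulus $T/2<r<T$ contained in $\Omega$, with $T$ large, and put $x=\log(r/T)$. By \eqref{eq:mass2}, $\iint\rho\,dx\,d\alpha\le CT^{-2\beta}$. By \eqref{eq:mom}, \eqref{eq:y} and Lemma \ref{l:level}, $\dv\Pi$ has mass at most $C/T$ on the annulus. Hence the $(x,\alpha)$-divergences of $(\Pi^{rr},\Pi^{r\alpha})$ and $(\Pi^{r\alpha},\Pi^{\alpha\alpha})$ have mass at most $CT^{-2}$. Set
\[
M(x)=\int\Pi^{rr}d\alpha,\qquad M_0=T^{1/2-2\beta},\qquad g=\frac{M_0}{M_0+M}.
\]
Then $\int|M'|\le CT^{-2}$ and $\int(1-g^2)\,dx\le CT^{-1/2}$. We have $|\Pi^{r\alpha}|\le T\rho(v^r)^2+\rho/T$ and $\rho\le T^{-2\beta}+T^2\rho^\gamma$. Therefore
\[
|\Pi^{r\alpha}|\le CT(\Pi^{rr}+M_0).
\]

Let $\zeta(x)$ be the distance to the ends of $(-\log2,0)$. Apply \eqref{eq:int} to the two rows of $\Pi$, each multiplied by $\zeta g$ and by a cutoff in $\alpha$. The bounds above survive mollification of $\Pi$, which justifies this. They give
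\[
\int|a_1|\,d\alpha\le M_0,\quad\int|b_1|\,d\alpha\le CTM_0,\quad\|\dv a\|_1\le CT^{-2},\quad\|\dv b\|_1\le CT^{-1}.
\]
Since $\det\Pi\ge P^2$, we obtain $\iint\zeta^2g^2\rho^{2\gamma}\le CT^{-2\beta-1/2}$. By H\"older's inequality,
\begin{equation}\label{eq:high}
\iint\zeta^2g^2\rho y\,dx\,d\alpha\le CT^{-2\beta-\vartheta/2}.
\end{equation}

The number $(v^\alpha)^2$ is at most $2(q^2+v^r)+y$ and also at most $2q^2$. Hence
\[
(v^\alpha)^2\le2(q^2+v^r)+g^2y-2(1-g^2)v^r .
\]
Multiply by $\zeta^2\varrho w$ and integrate in $\xi$. We estimate the three terms on the right.
\begin{itemize}
\item The first is $2\int\zeta^2\varrho\nabla\chi\cdot\nabla(r-w)$. It is $O(T^2)$, by \eqref{eq:weak} with test function $\zeta^2(r-w)$.
\item The second is $O(T^{3-\vartheta/2})$, by \eqref{eq:high}.
\item The third is $O(T^{5/2})$, since by \eqref{eq:weak} the flux of $\varrho wv$ through a.e.\ circle is $O(T^2)$.
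\end{itemize}
Thus $\int\zeta^2\varrho(v^\alpha)^2\le CT^{2-\vartheta/2}$.

On the set $\zeta\le T^{-\vartheta/6}$ we use the second bound in \eqref{eq:mass2} instead. Altogether $\int\varrho(v^\alpha)^2\le CT^{2-\vartheta/6}$ on the annulus. By \eqref{eq:mass2} the same bound, with $T=R$, holds on the rim $\Omega\cap\{r>R-C\}$. The Cauchy--Schwarz inequality and dyadic summation finish the proof.
\end{proof}

\begin{lemma}\label{l:iso}
Let $\tilde f(\alpha)$ be smooth, and let $W$ be the unit vector field in the direction of $\nabla(r-\tilde f)$. Then for a.e.\ $t$, with $n=\nabla w/q$,
\[
t\int_{w=t}(1-W\cdot n)+\frac{\beta'}2\int\varrho_0^{\gamma-1}d\alpha\le t\int_{w=t}(1-q+\Lambda q)+\frac12\|f'-\tilde f'\|_2^2+o(1),
\]
where $o(1)\to0$ as $t\to\infty$, uniformly in $R>t$.
\end{lemma}

\begin{proof}
On $E_t$ we have $\dv W=1/t+O(t^{-2})$. The divergence theorem on $E_t$ gives
\[
t\int_{w=t}W\cdot n=\int\big(t^2+tf_R+f_R'\tilde f'-\tfrac12\tilde f'^2\big)\,d\alpha-|E_t|+O(1/t).
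\]
Also $V(t)=\frac12\int(t+f_R)^2d\alpha-|E_t|$. Therefore
\begin{multline*}
J(t)=\int\big(f_R'\tilde f'-\tfrac12\tilde f'^2-\tfrac12f_R^2\big)\,d\alpha\\
+t\int_{w=t}(1-W\cdot n)-t\int_{w=t}(1-q+\Lambda q)+O(1/t).
\end{multline*}
Now use \eqref{eq:Lam} and \eqref{eq:y}--\eqref{eq:JR}.
\end{proof}

\section{Initial data and admissibility}\label{s:end}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Step 1: the limit $R\to\infty$.} Let $w_R$ be the limit constructed in the last section. By Lemma \ref{l:level}, a sequence $w_{R_j}$ converges locally uniformly to some $w$ with $|w-r|\le C$. For each $j$ choose a viscous solution with $\eps_j$ so small that
\begin{itemize}
\item it is within $1/j$ of $w_{R_j}$ on $\{r\le R_j/2\}$;
\item its gradient is within $1/j$ of $\nabla w_{R_j}$ in $L^1(\{w_{R_j}>1/j\})$;
\item $\int_{[1/j,R_j]}\tau\,d\lambda^{\eps_j}\le C$.
\end{itemize}
By Lemma \ref{l:comp}, the gradients of both sequences converge to $\nabla w$ in $L^1_{\rm loc}(\{w>0\})$. On $\{w\le0\}$ the densities tend to zero. So $\chi=-w_+^2/2$ is a weak solution on $\mathcal C$, and it satisfies \eqref{eq:mass2} and \eqref{eq:y}.

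\emph{Step 2: the initial density.} Write $\varrho^T(x)=\varrho(Tx)$ and let $T\to\infty$. Apply \eqref{eq:mass} with a smooth $\zeta(\alpha)\ge0$, cut off near the tip. By Lemma \ref{l:side} the last term is $O(t^{-\vartheta/12})$. Multiply by $t\eta(t/T)$, where $0\le\eta\in C_c(0,\infty)$, integrate in $t$, and let $R\to\infty$. This gives
\[
T^{-2}\int\zeta\,\eta(w/T)\varrho q^2\,d\xi\le\int\zeta\,\eta(r)\varrho_0\,dx+o(1).
\]
Since $\varrho y/w^2$ is integrable and $|w-r|\le C$, we may replace $q^2$ by $1$ and $w$ by $r$. So every weak limit of $\varrho^T$, as a measure on $\{r>0\}$, is at most $\varrho_0$.

Next multiply the inequality of Lemma \ref{l:iso} by $t$, integrate over $(T,2T)$, and let $R\to\infty$. Use \eqref{eq:Lam}, \eqref{eq:y}, the identity $w^2y=\varrho^{\gamma-1}$, and $2q(1-W\cdot n)\ge|\nabla w-qW|^2$. For $\mathcal A=\{1<r<2\}$ and any compact $\mathcal A'\subset\mathcal A$ we get
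\begin{multline}\label{eq:fin}
\int_{\mathcal A'}\big(w^2|\nabla w-qW|^2\big)(Tx)\,dx+\beta'\int_{\mathcal A}\big(\varrho_0^{\gamma-1}-(\varrho^T)^{\gamma-1}\big)\\
\le C\|f'-\tilde f'\|_2^2+o(1).
\end{multline}
Here we also used that $(\varrho^T)^{\gamma-1}$ is uniformly integrable, which holds because $\varrho^T$ is bounded in $L^1_{\rm loc}$ and $\gamma<2$.

Since $\tilde f$ is arbitrary, $\liminf\int_{\mathcal A}(\varrho^T)^{\gamma-1}\ge\int_{\mathcal A}\varrho_0^{\gamma-1}$. Any Young measure of $\varrho^T$ has mean at most $\varrho_0$, and $\varrho^{\gamma-1}$ is increasing and strictly concave. By Jensen's inequality the Young measure is $\delta_{\varrho_0}$. Together with $\limsup\int_{\mathcal A}\varrho^T\le\int_{\mathcal A}\varrho_0$, this gives $\varrho^T\to\varrho_0$ in $L^1(\mathcal A)$. By scaling and \eqref{eq:mass2}, the convergence holds in $L^1_{\rm loc}(\mathcal C)$.

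\emph{Step 3: the initial velocity.} We have $\psi-\phi_0=-r(w-r+f)+O(1)$. Integrating the bound $|E_t|\le C$ in $t$ gives $\int_{r<T}|w-r+f|\le CT$ for $T\ge1$. Hence $\int_{r<T}|\psi-\phi_0|\le CT^2$, and $\psi(Tx)/T\to\phi_0$ in $L^1_{\rm loc}$.

For $u=\nabla\psi$, Bernoulli's law reads
\[
\tfrac12|u|^2+\tfrac12\varrho^{\gamma-1}=ru^r-\psi=r\partial_r(\psi-\phi_0)-(\psi-\phi_0).
\]
Integration against a cutoff gives $\int_{r<T}(|u|^2+\varrho^{\gamma-1})\le CT^2$. The first equality then shows that $u^r(Tx)\to f$ in $L^1(\mathcal A)$.

For the angular component, $u^\alpha=wv^\alpha$ and $rW^\alpha\to-\tilde f'$. Also $q(Tx)\to1$ in measure, by \eqref{eq:y}. So \eqref{eq:fin} gives $u^\alpha(Tx)\to f'$ in $L^2(\mathcal A')$. By scaling and the $L^2$ bound, $u(Tx)\to\nabla\phi_0$ in $L^1_{\rm loc}(\mathcal C)$.

\emph{Step 4: admissibility.} Since $|\nabla\chi|\le w_+$, jump points lie in $\{w>0\}$. At such a point choose coordinates with $n=(1,0)$. The blow-up of $w$ is a piecewise linear function $w_\infty$ with velocities $v_\pm=(x_\pm,b)$. The blow-up of \eqref{eq:norm} gives $\rho_+x_+=\rho_-x_-=:m$. We must show that $x_+<x_-$.

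By a diagonal choice, $w_\infty$ is the limit, locally uniformly and in $W^{1,1}_{\rm loc}$, of rescaled viscous potentials $w_j$. We can also arrange that the rescaled fields $\mathbf F_j$ tend to $(\Lambda-1)v$ in $L^1_{\rm loc}$. Choose a disc $D$ of radius $d$ about the origin such that, along a subsequence, $\nabla w_j$ and $\mathbf F_j$ converge in $L^1(\partial D)$.

For $\hat w=w_j$ or $w_\infty$, let $\mathcal G(\hat w)$ be the integral over $t$ of the total curvature of $D\cap\{\hat w=t\}$. Let $\hat N(t)$ be the number of components of $D\cap\{\hat w<t\}$. These components are simply connected. Fix $T$ larger than all values of these functions on $D$. The Gauss--Bonnet formula with corners, integrated in $t$, gives
\[
\mathcal G(\hat w)=2\pi\int_{-\infty}^T\hat N\,dt-\int_{\partial D}\Big(\frac{T-\hat w}d+\angle(\nabla\hat w,n_D)\,|\nabla\hat w\cdot n_D^\perp|\Big),
\]
where $n_D$ is the outer normal and $\angle\in[0,\pi]$. The boundary integral converges as $j\to\infty$. For all but finitely many $t$, distinct components of $D\cap\{w_\infty<t\}$ are separated by a diameter on which $w_\infty>t$. So $\hat N(t)$ is lower semicontinuous in the limit, and $\liminf\mathcal G(w_j)\ge\mathcal G(w_\infty)$.

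Integrate the rescaled identity \eqref{eq:ent} over $D$. Since $\mu\ge0$ and $\Lambda S\ge-C$, we get $\int_{\partial D}\mathbf F_j\cdot n_D\ge\mathcal G(w_j)-o(1)$. The level curves of $w_\infty$ bend only on the diameter. Hence $\mathcal G(w_\infty)=2d\,b(\theta_+-\theta_-)$, with $\theta$ continuous along the segment from $v_-$ to $v_+$; for $b=0$ it is zero. Along this segment $d\big((\Lambda-1)x-b\theta\big)=\Phi\,d(\rho x)$. Therefore
\[
0\le\big[(\Lambda-1)x-b\theta\big]_-^+=\int_{x_-}^{x_+}\Phi\,d(\rho x)=-\int_{x_-}^{x_+}\frac{(\rho x-m)x}{\rho q^2}\,dx .
\]
The function $x\mapsto x(1-b^2-x^2)^\beta$ is odd, and for $x\ge0$ it first increases and then decreases to zero. So $(\rho x-m)x>0$ a.e.\ between $x_-$ and $x_+$. This forces $x_+<x_-$.
\end{proof}

\section{Wedges and corners with slip condition}

Let $\Sigma=\{r>0,\ 0<\alpha<\alpha_0\}$ with $0<\alpha_0<2\pi$. A weak solution in $\Sigma$ satisfies the \emph{slip condition} $\varrho\,\partial_n\chi=0$ if \eqref{eq:weak} holds for all Lipschitz $\zeta$ with compact support in $\bar\Sigma$.

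\begin{theorem}\label{th:wall}
Let $1<\gamma<2$. Let $f$ be Lipschitz and $\varrho_0\ge0$ bounded and measurable on $[0,\alpha_0]$. Then \eqref{eq:chi} has an admissible weak solution in $\Sigma$ that is locally Lipschitz on $\bar\Sigma$, satisfies the slip condition, and attains the data \eqref{eq:data} as in Theorem \ref{th:main}.
\end{theorem}

\begin{proof}
Extend the data evenly to the cone with $\Theta=2\alpha_0$. Choose $f_R$ and $\varrho_R$ even, and find the fixed point of Proposition \ref{p:visc} among even functions. The Morse perturbation may be taken smaller than $\eps$, so the solution constructed for Theorem \ref{th:main} is even. Now apply \eqref{eq:weak} to the even extension of $\zeta$.
\end{proof}

\begin{corollary}
For $1<\gamma<2$, each of the following problems for \eqref{eq:pf} has a global admissible self-similar weak solution:
\begin{enumerate}
\item reflection of a plane shock of any strength by a wedge of any angle, symmetric or not;
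\item Lighthill's problem of diffraction of a plane shock at a convex corner;
\item uniform flow of any Mach number onto a wedge of any angle;
\item the planar Riemann problem with finitely many constant states whose tangential velocities agree along the dividing rays.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case $\varrho_0$ is piecewise constant, and $\phi_0$ is continuous and piecewise linear.
\end{proof}

\begin{remark}
Case (2) is consistent with \cite{CFHX}, which excludes only regular solutions that are subsonic up to the corner. The corollary concerns the potential flow model, which omits the vortex sheets seen in physical Mach reflection and diffraction.
\end{remark}

\end{document}
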